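\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\LARGE\bf Spanning trees and bases of regular matroids}

\bigskip\bigskip

{\narrower

\noindent{\bf Abstract.} A graph with $m$ edges has at most $2^m$ spanning trees. We show that the optimal base of the exponential is $\sqrt{27/8}=1.8371\ldots$, and that the same is true for the bases of a regular matroid with $m$ elements. In both cases the maximum is of order $(27/8)^{m/2}\,m^{-1}\log m$. The proof combines a variational bound for the Laplacian of the universal cover with Seymour's decomposition theorem.

\par}

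\bigskip

\section{Introduction}

The search for graphs with many spanning trees is an old extremal problem. Grimmett (\cite{Gri}) proves that a graph with $n$ vertices and $m$ edges has at most $\frac1n\big(\frac{2m}{n-1}\big)^{n-1}$ of them. Bounds in terms of the degrees are given in \cite{Kos} and \cite{KNS}. When almost all degrees are equal to $4$, none of these bounds has a smaller exponential rate than the trivial bound $2^m$.

Much more is known for regular graphs. McKay (\cite{McK}) proves that, for fixed $d\geq3$, a $d$-regular graph has $O(c_d^{\,n}n^{-1}\log n)$ spanning trees, where $c_d=(d-1)^{d-1}/(d^2-2d)^{d/2-1}$, and that $c_d$ cannot be lowered. Chung and Yau (\cite{CY}) sharpen this bound and state that it is best possible up to a constant factor. Lyons (\cite{Lyo05}, \cite{Lyo10}) extends the method to irregular graphs and expresses the growth rate along a locally convergent sequence as a Fuglede--Kadison determinant. For planar graphs, Kenyon (\cite{Ken}) conjectured that the rate per edge is that of the square lattice, $1.7916\ldots$, and Stoimenow (\cite{Sto}) proves the upper bound $1.8393$. Planar bounds in terms of $n$ can be found in \cite{BuS}.

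Spanning trees are the bases of a graphic matroid, and the matrix-tree theorem extends to all \textit{regular} matroids, those represented by totally unimodular matrices. Seymour (\cite{Sey}) shows that these are built from graphic matroids, their duals and one matroid $R_{10}$ with ten elements.

Let $t(m)$ be the largest number of spanning trees of a graph with $m$ edges, with no condition on its vertices or degrees. Let $\beta(m)\geq t(m)$ be the largest number of bases of a regular matroid with $m$ elements. To our knowledge, the exponential growth rate was not known for either sequence. We determine both sequences up to a constant factor. Throughout the paper,
$$\alpha=\sqrt{27/8}=1.83711\ldots$$
The two results below summarize Theorems 5.1, 5.5 and 6.3.

\begin{theorem}
A regular matroid with $m\geq1$ elements has fewer than $\alpha^m$ bases. If $m\geq7$, it has at most $162\,\alpha^{m-10}$ bases, with equality only for $R_{10}$.
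\end{theorem}

\begin{theorem}
There are constants $c,C>0$ such that, for all $m\geq2$,
$$c\,\frac{\log m}{m}\,\alpha^m\leq t(m)\leq\beta(m)\leq C\,\frac{\log m}{m}\,\alpha^m.$$
\end{theorem}

Since $\alpha^2=c_4$, this means that neither mixing degrees nor gluing graphs to duals of graphs gains more than a constant factor over the best $4$-regular graphs. In terms of matrices, Theorem 1.1 says that a totally unimodular $p\times q$ matrix has fewer than $\alpha^{p+q}$ non-zero minors. Although no planarity is assumed, $\alpha$ is smaller than the constant of \cite{Sto}.

The new part of these statements is the upper bounds. Section 3 bounds the determinant of the Laplacian by a product with one factor for each edge. Section 4 applies this to graphs, with a constant small enough for the induction over Seymour's decomposition in Section 5. The lower bound is needed for every $m$, so we give a proof of it in Section 6.

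\section{Definitions and Facts}

\subsection{Basic structures}

Let $G=(V,E)$ be a connected graph with $n$ vertices and $m$ edges, and let $\tau(G)$ be its number of spanning trees. We write $d_v$ for the degree of $v$. We call $G$ \textit{reduced} if it is simple and all its degrees are at least $3$.

Suppose that $G$ is reduced. Its \textit{Laplacian} $\Delta$ has entries $\Delta(v,v)=d_v$, $\Delta(u,v)=-1$ if $u\sim v$, and $0$ otherwise. The matrix $P$ has entries $P(u,v)=1/\sqrt{d_ud_v}$ if $u\sim v$, and $0$ otherwise. Its eigenvalues are $1=\lambda_1>\lambda_2\geq\dots\geq\lambda_n\geq-1$. For $U\subset V$, we write $\Delta_U$ and $P_U$ for the principal submatrices indexed by $U$. The matrix-tree theorem gives, for any vertex $u$,
\begin{equation}\label{eq:mt}
\tau(G)=\det\Delta_{V\setminus\{u\}}=\frac{\prod_v d_v}{2m}\prod_{i\geq2}(1-\lambda_i).
\end{equation}

The ratio $\det\Delta_{V\setminus\{u,v\}}/\tau(G)$ is the effective resistance between two distinct vertices $u$ and $v$. If they are not adjacent, the edges at $u$ and the edges at $v$ form disjoint cuts. The Nash-Williams inequality (see \cite{LP}) then bounds the resistance from below by $1/d_u+1/d_v$, so
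\begin{equation}\label{eq:two}
\tau(G)\leq\frac{d_ud_v}{d_u+d_v}\det\Delta_{V\setminus\{u,v\}}.
\end{equation}

For matroids we follow \cite{Oxl}. We write $b(M)$ for the number of bases of $M$. It is invariant under duality. Regular matroids are binary, and their minors and duals are regular. A matroid is \textit{cosimple} if its dual is simple. If $\mathrm{rk}$ and $\mathrm{rk}^*$ are the rank functions of $M$ and of its dual, the \textit{connectivity} of a partition $(X,Y)$ of the ground set is
$$\lambda(X)=\mathrm{rk}(X)+\mathrm{rk}(Y)-\mathrm{rk}(M)=\mathrm{rk}(X)+\mathrm{rk}^*(X)-|X|.$$
The matroid is \textit{$3$-connected} if no partition has $\lambda(X)<\min(2,|X|,|Y|)$.

We put
$$h(m)=\beta(m)\,\alpha^{-m},\qquad \kappa=162\,\alpha^{-10}=0.36995\ldots$$

\subsection{Seymour's decomposition}

We use the decomposition theorem in the following form, see also Chapter 13 of \cite{Oxl}.

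\begin{theorem}[\cite{Sey}]\label{thm:sey}
A $3$-connected regular matroid $M$ is graphic, is cographic, is isomorphic to $R_{10}$, or has a minor isomorphic to $R_{12}$. In the last case its ground set has a partition $(X,Y)$ with $|X|,|Y|\geq6$ and $\lambda(X)=2$, and $M$ is the $3$-sum of two regular matroids $M_X$ and $M_Y$ along this partition.
\end{theorem}

Here is the meaning of the last assertion. Represent $M$ by vectors over $\mathbb{F}_2$. The spans $\langle X\rangle$ and $\langle Y\rangle$ meet in a plane $W=\{0,w_1,w_2,w_3\}$. Then $M_X$ is the matroid of $X$ together with three new elements $w_1,w_2,w_3$, and $M_Y$ is defined in the same way.

The matroid $R_{10}$ has $10$ elements and $162$ bases. The matroid $R_{12}$ has $12$ elements and $441$ bases.

\subsection{Universal cover}

Let $G$ be reduced and let $U\subset V$ be non-empty. The preimage $\widetilde U$ of $U$ in the universal covering tree of $G$ induces a forest. Degrees always refer to $G$, not to this forest. If $A$ is a bounded operator on $\ell^2(\widetilde U)$ commuting with the deck transformations, its \textit{trace} is
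$$\Tr A=\sum_{v\in U}A(\tilde v,\tilde v),$$
where $\tilde v$ is any lift of $v$. The trace is non-negative on positive operators and satisfies $\Tr AB=\Tr BA$. We keep the symbol $\tr$ for finite matrices.

Along a smooth path $A_s$ of positive invertible operators of this kind, we have (\cite{FK})
\begin{equation}\label{eq:der}
\frac{d}{ds}\Tr\log A_s=\Tr\big(A_s^{-1}A_s'\big).
\end{equation}
Take $A_s=(1-s)H+sQ$, with $H$ and $Q$ positive and invertible. The second derivative is $-\Tr\big(A_s^{-1/2}(Q-H)A_s^{-1/2}\big)^2\leq0$. Comparing with the tangent at $s=0$, we get
\begin{equation}\label{eq:tangent}
\Tr\log Q\leq\Tr\log H+\Tr(H^{-1}Q)-|U|.
\end{equation}

Let $\widetilde P_U$ be the lift of $P_U$ to $\ell^2(\widetilde U)$. Its norm is at most $\varrho=2\sqrt2/3<1$. Indeed, root the covering tree, and for a vertex $v$ with parent $u$ write
$$\frac{2|f(u)f(v)|}{\sqrt{d_ud_v}}\leq\frac{\sqrt2\,|f(v)|^2}{d_v}+\frac{|f(u)|^2}{\sqrt2\,d_u}.$$
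In the sum over all edges, the coefficient of $|f(v)|^2$ is at most $(d_v+1)/(\sqrt2\,d_v)\leq\varrho$.

We can thus define the \textit{tree entropy} (\cite{Lyo05}, \cite{Lyo10}), here without normalization:
\begin{equation}\label{eq:Phi}
\Phi(U)=\sum_{v\in U}\log d_v+\Tr\log(I-\widetilde P_U)=\sum_{v\in U}\log d_v-\sum_{k\geq1}\frac{\Tr\widetilde P_U^{\,k}}{k}.
\end{equation}
As in \cite{McK}, distinct closed walks from $\tilde v$ project to distinct closed walks from $v$ with the same weight. Hence
\begin{equation}\label{eq:walks}
0\leq\Tr\widetilde P_U^{\,k}\leq\tr P_U^k.
\end{equation}
If $U\neq V$, the spectral radius of $P_U$ is less than $1$. Expanding $\log\det(I-P_U)$ in the same series gives
\begin{equation}\label{eq:cover}
\log\det\Delta_U\leq\Phi(U).
\end{equation}

\section{Laplacian on the universal cover}

In this section $G$ is reduced. We apply (\ref{eq:tangent}) to an operator $H$ whose inverse and determinant are explicit on every tree. It is the precision operator of a Gaussian Markov field, familiar from the Bethe approximation and the weighted Ihara formula, see \cite{WF} for example. Its parameters are chosen so that the bound is exact in degree $4$ and splits into a sum over edges.

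\subsection{Comparison operator}

For an edge $uv$, of $G$ or of its cover, let
$$\rho_{uv}=\frac{4}{3\sqrt{d_ud_v}}.$$
Let $E(U)$ be the set of edges with both ends in $U$. Define $H$ on $\ell^2(\widetilde U)$ by
$$H(v,v)=1+\sum_{u\in\widetilde U,\ u\sim v}\frac{\rho_{uv}^2}{1-\rho_{uv}^2},\qquad H(u,v)=-\frac{\rho_{uv}}{1-\rho_{uv}^2}\quad\text{if }u\sim v,$$
all other entries being $0$.

\begin{lemma}\label{lem:H}
The operator $H$ is bounded, positive and invertible. We have $H^{-1}(v,v)=1$, $H^{-1}(u,v)=\rho_{uv}$ if $u\sim v$, and
$$\Tr\log H=-\sum_{uv\in E(U)}\log(1-\rho_{uv}^2).$$
\end{lemma}

\begin{proof}
Consider one component of the forest and root it at any vertex $o$. If $v$ has parent $u$, put $(Rf)(v)=\rho_{uv}f(u)$ and $(Df)(v)=f(v)/(1-\rho_{uv}^2)$. At the root, put $(Rf)(o)=0$ and $(Df)(o)=f(o)$. Comparing entries shows that, on this component,
$$H=(I-R)^*D\,(I-R).$$
All degrees are at least $3$, so $I\leq D\leq\frac{81}{65}I$ and
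$$\|R\|^2\leq\sup_u\sum_{v\sim u}\rho_{uv}^2\leq\frac{16}{27}.$$
These bounds do not depend on the component, which proves the first assertion.

Let $g=(I-R)^{-1}\delta_o$. Its value at $v$ is the product of the $\rho$'s along the path from $o$ to $v$. Since $R^*\delta_o=0$, we have $Hg=\delta_o$. As $o$ is arbitrary, this gives the entries of $H^{-1}$.

For $s\in[0,1]$, let $H_s$ be obtained by replacing each $\rho_{uv}$ by $s\rho_{uv}$. The same arguments apply to $H_s$, and $H_0=I$. In (\ref{eq:der}), an edge of $E(U)$ with parameter $x=s\rho_{uv}$ contributes $\rho_{uv}$ times
$$2\,\frac{d}{dx}\frac{x^2}{1-x^2}-2x\,\frac{d}{dx}\frac{x}{1-x^2}=\frac{2x}{1-x^2}.$$
Integration over $s$ gives the last formula.
\end{proof}

\subsection{Contribution of an edge}

For $a,b\geq3$, define
\begin{align*}
\psi(a)&=\frac1a\Big(\frac12+\log\frac{2a}{3}\Big),\\
\varphi(a,b)&=\psi(a)+\psi(b)-\frac{4}{ab}-\log\Big(1-\frac{16}{9ab}\Big).
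\end{align*}

\begin{prop}\label{prop:edge}
For every non-empty $U\subset V$,
$$\Phi(U)\leq\sum_{uv\in E(U)}\varphi(d_u,d_v)+\sum_{\substack{uv\in E\\ u\in U,\ v\notin U}}\psi(d_u).$$
\end{prop}

\begin{proof}
Take $Q=\frac32(I-\widetilde P_U)$. By Lemma \ref{lem:H},
$$\Tr(H^{-1}Q)=\frac32|U|-3\sum_{uv\in E(U)}\frac{\rho_{uv}}{\sqrt{d_ud_v}}=\frac32|U|-\sum_{uv\in E(U)}\frac{4}{d_ud_v}.$$
So (\ref{eq:tangent}) gives
$$\Phi(U)\leq\sum_{v\in U}\Big(\frac12+\log\frac{2d_v}{3}\Big)-\sum_{uv\in E(U)}\Big(\frac{4}{d_ud_v}+\log(1-\rho_{u v}^2)\Big).$$
The term of a vertex $v$ equals $d_v\psi(d_v)$. We share it equally among the edges at $v$.
\end{proof}

Here are the values that we need, rounded to five decimals. They are to be compared with $\log\alpha\approx0.60820$.

\begin{center}
\begin{tabular}{c|c|ccc}
$a$ & $\psi(a)$ & $\varphi(a,3)$ & $\varphi(a,4)$ & $\varphi(a,5)$\\ \hline
$3$ & $0.39772$ & $0.57105$ & $0.59493$ & $0.59799$\\
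$4$ & $0.37021$ & & $0.60820$ & $0.60409$\\
$5$ & $0.34079$ & & & $0.59536$\\
$6$ & $0.31438$ & & &
\end{tabular}
\end{center}

\begin{lemma}\label{lem:num}
The function $\psi$ is decreasing on $[3,\infty)$. We have $\varphi(4,4)=\log\alpha$, and $\varphi(a,b)<\log\alpha-0.004$ for all other pairs of integers $a,b\geq3$.
\end{lemma}

\begin{proof}
We have $a^2\psi'(a)=\frac12-\log\frac{2a}3<0$, and
$$\varphi(4,4)=\frac12\log\frac83+\log\frac98=\frac12\log\frac{27}8.$$
The other pairs with $a,b\leq5$ are in the table.

The function $-\log(1-z)/z$ is increasing and is less than $9/8$ at $z=16/81$. Hence
$$\varphi(a,b)\leq\bar\varphi(a,b):=\psi(a)+\psi(b)-\frac2{ab}.$$
For $a\geq3$ and $b\geq5$, we have $b^2\,\partial_b\bar\varphi=\frac12+\frac2a-\log\frac{2b}{3}\leq\frac76-\log\frac{10}{3}<0$. As $\bar\varphi$ is symmetric, it follows that for $b\geq6$,
$$\varphi(a,b)\leq\max\big(\bar\varphi(3,6),\bar\varphi(4,6),\bar\varphi(5,6)\big)<0.602.$$
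The case $a\geq6$ follows by symmetry.
\end{proof}

\section{Reduced graphs}

The previous section shows that each edge contributes a factor at most $\alpha$. We now improve the resulting bound $\alpha^m$ in two ways: first by an explicit constant, then by a factor tending to $0$.

\begin{theorem}\label{thm:const}
If $G$ is reduced and $m\geq7$, then $\tau(G)<\kappa\alpha^m$.
\end{theorem}

\begin{proof}
Since $-\log\kappa<0.995$, it suffices to show that
$$\Lambda:=m\log\alpha-\log\tau(G)\geq0.995.$$
We take as \textit{roots} either one vertex or two non-adjacent vertices, and let $U$ be the set of the other vertices. The \textit{loss} of an edge is $\log\alpha$ minus its term in Proposition \ref{prop:edge}. By (\ref{eq:cover}), $m\log\alpha-\log\det\Delta_U$ is at least the total loss. By Lemma \ref{lem:num} and the table, all losses are non-negative, and:
\begin{itemize}
\item an edge at a root loses at least $0.2104$, and at least $0.026$ more if its other end has degree $4$;
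\item an edge of $E(U)$ loses at least $0.013$ if its ends have degrees $3$ and $4$, and at least $0.037$ if both have degree $3$.
\end{itemize}

If some vertex has degree at least $5$, we take it as the only root. Then (\ref{eq:mt}) gives $\Lambda\geq5\times0.2104>1$.

Suppose now that all degrees are $3$ or $4$, and that $n\geq6$. The roots are a vertex $u$ of largest degree and a vertex $v\neq u$ not adjacent to it, and we use (\ref{eq:two}). Besides the amount $0.2104$ for each edge at a root, we count the following losses, assigned to the neighbors $x$ of $u$. If $d_x=4$, we assign to $x$ the additional $0.026$ of the edge $ux$. If $d_x=3$, we assign to it $0.013$ from each of its edges in $E(U)$. No edge gives more than its loss. Every neighbor of $u$ receives at least $0.013$, and at least $0.026$ if it is not adjacent to $v$.

If $d_u=d_v=4$, then
$$\Lambda\geq8\times0.2104+4\times0.013-\log2>1.04.$$
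If $d_u=4$ and $d_v=3$, then some neighbor of $u$ is not adjacent to $v$, so
$$\Lambda\geq7\times0.2104+5\times0.013-\log\tfrac{12}{7}>0.998.$$
If $G$ is cubic and $n\geq8$, then $E(U)$ has at least six edges, and directly
$$\Lambda\geq6\times0.2104+6\times0.037-\log\tfrac32>1.07.$$

There remain the reduced graphs on five vertices, whose complements are matchings, and the cubic graphs on six vertices. We check the theorem on them directly.
\begin{center}
\begin{tabular}{c|ccccc}
$G$ & $4$-wheel & $K_5\setminus e$ & prism & $K_{3,3}$ & $K_5$\\ \hline
$m$ & $8$ & $9$ & $9$ & $9$ & $10$\\
$\tau(G)$ & $45$ & $75$ & $75$ & $81$ & $125$\\
$\lfloor\kappa\alpha^m\rfloor$ & $48$ & $88$ & $88$ & $88$ & $162$
\end{tabular}
\end{center}
The inequality is strict in each column.
\end{proof}

The next proof follows McKay's argument for regular graphs (\cite{McK}), with Proposition \ref{prop:edge} in place of the computation on the regular tree.

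\begin{theorem}\label{thm:log}
There is a constant $C_0$ such that every reduced graph satisfies
$$\tau(G)\leq C_0\,\frac{\log m}{m}\,\alpha^m e^{-0.004\,m'},$$
where $m'$ is the number of edges having an end of degree different from $4$.
\end{theorem}

\begin{proof}
Let $L$ be the smallest odd positive integer such that $n\varrho^L\leq1$. Then $L=O(\log m)$. Since $L$ is odd, for every $x\in[-1,1)$,
$$\log(1-x)+\sum_{k=1}^L\frac{x^k}{k}=-\int_0^x\frac{y^L}{1-y}\,dy\leq0.$$
Apply this to $\lambda_2,\dots,\lambda_n$ in (\ref{eq:mt}). Using (\ref{eq:Phi}) and (\ref{eq:walks}), we obtain
\begin{align*}
\log\tau(G)&\leq\sum_v\log d_v-\log(2m)-\sum_{k=1}^L\frac{\tr P^k-1}{k}\\
&\leq\Phi(V)-\log(2m)+\sum_{k=1}^L\frac1k+n\sum_{k>L}\varrho^k.
\end{align*}
The last two terms add up to at most $\log L+1+1/(1-\varrho)$. By Proposition \ref{prop:edge} and Lemma \ref{lem:num}, $\Phi(V)\leq m\log\alpha-0.004\,m'$.
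\end{proof}

\section{Regular matroids}

The number of bases of a $3$-sum is a sum of five products. A bound $C\alpha^m$ for the pieces, with $C$ unspecified, would therefore lose a constant factor at each gluing, and there can be linearly many gluings. The point of this section is that the constant $\kappa$ reproduces itself.

\begin{theorem}\label{thm:main}
If $M$ is a regular matroid with $m\geq7$ elements, then $b(M)\leq\kappa\alpha^m$, with equality only for $R_{10}$.
\end{theorem}

We first treat the separations of $M$, by increasing order. In the three lemmas below, $M$ is regular and has $m$ elements.

\begin{lemma}\label{lem:sp}
If $m\geq2$ and $M$ is not both simple and cosimple, then
$$b(M)\leq\beta(m-1)+\beta(m-2).$$
The numbers $\beta(1),\dots,\beta(6)$ are at most $1,2,3,5,8,16$. In particular, $h(5)$ and $h(6)$ are at most $16\,\alpha^{-6}=\frac98\kappa$.
\end{lemma}

\begin{proof}
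By duality we may suppose that $M$ is not simple. Deleting a loop does not change $b(M)$. If $e$ and $f$ are parallel, then $b(M)=b(M\setminus e)+b(M/e\setminus f)$. This proves the inequality.

A non-empty simple and cosimple matroid has rank and corank at least $2$, hence at least four elements. If it is binary, its rank and corank are then at least $3$, because a binary line has three points. So it has at least six elements. If it has exactly six, it is the Fano plane minus a point, which has $16$ bases. The bounds now follow from $\beta(0)=\beta(1)=1$.
\end{proof}

\begin{lemma}\label{lem:2sum}
If $M$ is simple and cosimple but not $3$-connected, then there is $\ell$ with $5\leq\ell\leq m/2$ and $b(M)\leq2\beta(\ell)\beta(m-\ell)$.
\end{lemma}

\begin{proof}
Take a partition $(X,Y)$ with $\ell=|X|\leq|Y|$ and $\lambda(X)<\min(2,\ell)$. If $\ell\leq2$, then $\mathrm{rk}(X)=\mathrm{rk}^*(X)=\ell$. If $\ell=3$, both ranks are at least $2$, and they are not both equal to $2$, since a circuit and a cocircuit of a binary matroid have an even intersection. If $\ell=4$, both ranks are at least $3$. Each case contradicts the bound on $\lambda(X)$, so $\ell\geq5$.

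As $\lambda(X)\leq1$, every basis has $\mathrm{rk}(X)$ elements in $X$ or $\mathrm{rk}(Y)$ elements in $Y$. Therefore $b(M)\leq b(M|X)\,b(M/X)+b(M|Y)\,b(M/Y)$.
\end{proof}

\begin{lemma}\label{lem:3sum}
Let $M$ be a $3$-sum as in Theorem \ref{thm:sey}, and let $\ell=|X|$. Then
$$b(M)\leq\tfrac72\,\beta(\ell)\beta(m-\ell).$$
If moreover $h(\ell)\leq\frac98\kappa$, $h(\ell+1)\leq\kappa$ and $h(\ell+2)\leq\kappa$, then
$$b(M)\,\alpha^{-m}\leq0.99\,\max\big(h(m-\ell),h(m-\ell+2)\big).$$
\end{lemma}

\begin{proof}
Consider the independent sets $I\subset X$ such that $\langle I\rangle+W=\langle X\rangle$, and call $\langle I\rangle\cap W$ the \textit{type} of $I$. Let $p$, $q_i$ and $r$ be the numbers of such sets of type $W$, $\langle w_i\rangle$ and $\{0\}$. We choose the indices so that $q_1\geq q_2\geq q_3$, and put
$$q=q_1+q_2+q_3,\qquad s_i=q-q_i.$$
Letters with a prime denote the same quantities for $Y$.

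If $I\cup J$ is a basis of $M$, with $I\subset X$ and $J\subset Y$, then projecting modulo $\langle Y\rangle$ shows that $\langle I\rangle+W=\langle X\rangle$, and similarly for $J$. For two sets of this kind, $\langle I\rangle\cap\langle J\rangle$ is the intersection of their types. By counting dimensions, $I\cup J$ is a basis exactly when the types are complementary in $W$. Thus
\begin{equation}\label{eq:pair}
b(M)=pr'+rp'+q_1s_1'+q_2s_2'+q_3s_3'.
\end{equation}

The bases of $M_X$ meeting $\{w_1,w_2,w_3\}$ in $\emptyset$, $\{w_i\}$ and $\{w_i,w_j\}$ are counted by $p$, $s_i$ and $r$. By deleting, contracting or keeping each $w_i$, we get regular matroids whose numbers of bases give, for $i\neq j$,
\begin{equation}\label{eq:minors}
\begin{gathered}
p,\ r,\ s_i\leq\beta(\ell),\qquad p+s_i,\ r+s_i\leq\beta(\ell+1),\\
p+r+s_i+s_j\leq\beta(\ell+2).
\end{gathered}
\end{equation}
The same holds for $Y$, with $m-\ell$ in place of $\ell$. Since $2q=s_1+s_2+s_3$, the first assertion follows from (\ref{eq:pair}).

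We also need a quadratic relation, classical for electrical networks with three terminals. Take a totally unimodular real representation of $M_X$ of full row rank, with signs such that $w_1+w_2+w_3=0$, and let $S=\sum_{e\in X}ee^T$. The Cauchy--Binet formula gives
$$\det\big(S+x\,w_1w_1^T+y\,w_2w_2^T\big)=p+s_1x+s_2y+rxy,$$
and similarly for the other pairs of indices. Here $p>0$. For the scalar product defined by $S^{-1}$, the squared length of $w_i$ is therefore $s_i/p$, and the Gram determinant of $(w_1,w_2)$ is $r/p$. The scalar product of $w_1$ and $w_2$ is $(s_3-s_1-s_2)/(2p)=-q_3/p$. Hence
\begin{equation}\label{eq:quad}
pr=s_1s_2-q_3^2=q_1q_2+q_2q_3+q_3q_1\leq q^2/3.
\end{equation}

Put $Z=\max\big(\beta(m-\ell),\alpha^{-2}\beta(m-\ell+2)\big)$. By (\ref{eq:minors}) for $Y$, each of $p',r',s_i'$ is at most $Z$, while a sum $p'+r'+s_i'+s_j'$ is at most $(4-\frac58)Z$. We extract as many such sums as possible from (\ref{eq:pair}). Let
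$$y=\min\big(p,\ r,\ q/2,\ q-q_1\big).$$
There are non-negative numbers $y_{12},y_{13},y_{23}$ with sum $y$ such that, for each $i$, the two of them carrying the index $i$ add up to at most $q_i$. To find them, start from $y_{ij}=q_i+q_j-q/2$ if $q_1\leq q/2$, and from $(y_{12},y_{13},y_{23})=(q_2,q_3,0)$ otherwise, and scale down. After subtracting $\sum y_{ij}(p'+r'+s_i'+s_j')$ from (\ref{eq:pair}), all coefficients remain non-negative. So
\begin{equation}\label{eq:F}
b(M)\leq FZ,\qquad\text{where}\quad F=p+q+r-\tfrac58y.
\end{equation}

To bound $F$, we divide $p,q_i,r$, and with them $q,s_i,y,F$, by $\kappa\alpha^\ell$, keeping the same letters. By hypothesis, (\ref{eq:minors}) gives
$$p,\ r,\ s_3\leq\tfrac98,\qquad p+s_3,\ r+s_3\leq\alpha,\qquad p+r+q+q_1\leq\tfrac{27}8.$$
We distinguish three cases.

Suppose that $q\leq\frac98$. From $(\frac98-p)(\frac98-r)\geq0$ and (\ref{eq:quad}) we get $p+r\leq\frac98+\frac89pr\leq\frac32$. Thus $F\leq\frac{21}{8}$.

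Suppose that $q>\frac98$ and that $y$ equals $q/2$ or $q-q_1$. Since $q_1\geq q/3$, in both situations $q_1+\frac58y\geq\frac{31}{48}q$. Thus $F\leq\frac{27}8-\frac{31}{48}\cdot\frac98<2.65$.

Suppose finally that $y$ equals $p$ or $r$. The constraints are symmetric in $p$ and $r$, so we may take $y=r$. Since $q_3\leq s_3/2$,
$$F=(p+s_3)+q_3+\tfrac38r\leq\alpha+\tfrac12s_3+\tfrac38(\alpha-s_3)\leq\tfrac{11}8\alpha+\tfrac9{64}<2.67.$$

In all cases (\ref{eq:F}) gives $b(M)\leq2.67\,\kappa\,\alpha^\ell Z$, and $2.67\,\kappa<0.99$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We use induction on $m$. With Lemma \ref{lem:sp}, we then know that $h(j)\leq\frac98\kappa$ for $5\leq j<m$, and $h(j)\leq\kappa$ for $7\leq j<m$.

If $M$ is not both simple and cosimple, we apply Lemma \ref{lem:sp}. For $m=7$ it gives $b(M)\leq24$, while $\kappa\alpha^7=26.1\ldots$ For $m=8$ it gives $b(M)\leq26+16<48=\kappa\alpha^8$. For $m\geq9$ it gives $b(M)\leq(\alpha^{-1}+\alpha^{-2})\kappa\alpha^m$, and $\alpha^{-1}+\alpha^{-2}<0.85$.

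If $M$ is simple and cosimple but not $3$-connected, Lemma \ref{lem:2sum} gives $b(M)\alpha^{-m}\leq2(\frac98\kappa)^2<\kappa$.

If $M$ is $3$-connected, we use Theorem \ref{thm:sey}. When $M$ is graphic or cographic, $M$ or its dual is the matroid of a reduced graph, and Theorem \ref{thm:const} applies. For $R_{10}$ there is equality. For $R_{12}$ we have $441<\kappa\alpha^{12}=546.75$. In the remaining case $M$ is a $3$-sum and $m\geq13$. Let $X$ be the smaller side, so that $\ell\geq6$ and $m-\ell\geq7$. Both $\ell+2$ and $m-\ell+2$ are less than $m$, and Lemma \ref{lem:3sum} gives $b(M)\leq0.99\,\kappa\alpha^m$.
\end{proof}

Together with the values in Lemma \ref{lem:sp}, this proves Theorem 1.1. Every reduction above gains a fixed factor, which allows us to carry over the polynomial correction as well.

\begin{theorem}\label{thm:order}
There is a constant $C$ such that $h(m)\leq C\,m^{-1}\log m$ for all $m\geq2$.
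\end{theorem}

\begin{proof}
Write $f(m)=m^{-1}\log m$. Let $m\geq13$, and go through the cases of the previous proof with a matroid having $\beta(m)$ bases. If it comes from a reduced graph, then $h(m)\leq C_0f(m)$ by Theorem \ref{thm:log}. Otherwise there is $\ell$ with $2\leq\ell\leq m/2$ such that
\begin{align}
h(m)&\leq0.99\max_{m-\ell\leq j<m}h(j),\label{eq:r1}\\
h(m)&\leq4\,h(\ell)\,h(m-\ell)\qquad\text{if }\ell>2.\label{eq:r2}
\end{align}
Indeed, we take $\ell=2$ in the case of Lemma \ref{lem:sp}. In the case of Lemma \ref{lem:2sum}, we have $2h(\ell)\leq\frac94\kappa<0.99$. The hypotheses of Lemma \ref{lem:3sum} hold by Theorem \ref{thm:main} and Lemma \ref{lem:sp}.

The sequence $h$ is bounded, and (\ref{eq:r1}) gives $\limsup h\leq0.99\limsup h$. So $h$ tends to $0$. Choose $m_0\geq400$ such that $h(\ell)\leq1/8$ for all $\ell>m_0/200$. Then choose $C\geq C_0$ such that $h(j)\leq Cf(j)$ for $2\leq j\leq m_0$.

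For $m>m_0$ we argue by induction, using $f(j)\leq\frac mjf(m)$ for $j\leq m$. If $\ell\leq m/200$, then (\ref{eq:r1}) gives $h(m)\leq0.99\cdot\frac{200}{199}\,Cf(m)$. If $\ell>m/200$, then (\ref{eq:r2}) gives $h(m)\leq4\cdot\frac18\cdot2\,Cf(m)$. Both are at most $Cf(m)$.
\end{proof}

\section{Lower bound}

We use a random $4$-regular graph conditioned to have logarithmic girth. The tools are standard: a switching, as in \cite{MWW}, and the count of closed walks of Broder and Shamir (\cite{BrS}).

Let $n$ be a large even integer and let $g=\lfloor\frac1{10}\log_3n\rfloor$. Attach four half-edges to each of $n$ vertices. Let $\Omega$ be the set of pairings of the half-edges whose graph has no cycle of length at most $g$, loops and double edges included. By a theorem of Erd\H{o}s and Sachs (\cite{ES}), there is a $4$-regular graph of girth greater than $g$ on every even number of vertices larger than $3^{g+2}$. So $\Omega$ is not empty, and we give it the uniform measure.

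\begin{lemma}\label{lem:switch}
A given set of $j\leq\sqrt n$ disjoint pairs is contained in the pairing with probability at most $\big(4n-O(\sqrt n)\big)^{-j}$.
\end{lemma}

\begin{proof}
Let $F$ be a set of at most $\sqrt n$ pairs, and let $xy$ be a further pair, joining the vertices $u$ and $v$. Take a pairing in $\Omega$ that contains $F$ and $xy$. It has $4n-O(\sqrt n)$ ordered pairs $x'y'$ that are not in $F$ and whose two ends are at distance greater than $g$ from $u$ and $v$. Choose one, and replace $xy$ and $x'y'$ by $xx'$ and $yy'$.

A cycle through a new edge contains an old path from $\{u,v\}$ to an end of $x'y'$, or else an old path from $u$ to $v$ avoiding $xy$. Either way its length exceeds $g$. So the new pairing is in $\Omega$ and contains $F$. It determines $x'$ and $y'$, and hence the old pairing. The conditional probability of $xy$ given $F$ is thus at most $1/(4n-O(\sqrt n))$. We apply this to the $j$ pairs in turn.
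\end{proof}

Let $N_k$ be the number of closed walks of length $k$, with a marked first step, that do not backtrack, including between the last step and the first. Note that $N_k=0$ for $k\leq g$.

\begin{lemma}\label{lem:Nk}
Uniformly for $g<k\leq(\log n)^2$, we have $\mathbb{E}N_k\leq3^k\big(1+O(n^{-1/20})\big)$.
\end{lemma}

\begin{proof}
View a possible walk as a sequence of half-edges. If it uses $j$ distinct pairs, give it the weight $(4n)^{-j}$. By Lemma \ref{lem:switch}, its probability is at most $1+O(k/\sqrt n)$ times its weight.

The graph traced by the walk is connected and has no vertex of degree $1$. If it is a cycle of length $j$, then $j$ divides $k$, and there are at most $(12n)^j$ such walks. These walks have total weight at most $\sum_{j\mid k}3^j=3^k\big(1+O(3^{-g/2})\big)$.

Otherwise the graph has $i\geq2$ independent cycles, and exactly $i$ steps use a new pair to reach a vertex already visited. The walk is determined by its first half-edge, its choices among the three exits at each step, the times of these $i$ steps, and the arrival half-edges of the $j$ new pairs. These walks have total weight at most
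$$\sum_{j\leq k}\ \sum_{i\geq2}4n\cdot3^k\,k^i\,(4k)^i\,(4n)^{j-i}\,(4n)^{-j}=O\big(3^kk^5/n\big).$$
Adding the two contributions proves the lemma.
\end{proof}

\begin{theorem}
There is a constant $c>0$ such that $t(m)\geq c\,\alpha^m\,m^{-1}\log m$ for all $m\geq2$.
\end{theorem}

\begin{proof}
The sequence $t$ is non-decreasing, so it is enough to treat $m=2n$ with $n$ large and even. Let $4=\mu_1\geq\dots\geq\mu_n$ be the adjacency eigenvalues of the random graph $G$. Let $\mathcal Z$ be the multiset of the $2n-2$ roots of the polynomials $z^2-\mu_iz+3$, for $i\geq2$. The Ihara--Bass formula (\cite{Bas}) reads
\begin{equation}\label{eq:ihara}
N_k=3^k+1+n\big(1+(-1)^k\big)+\sum_{z\in\mathcal Z}z^k.
\end{equation}

The non-real elements of $\mathcal Z$ have modulus $\sqrt3$. For the even integer $k=2\lceil2\log_3n\rceil$, we deduce that
$$0\leq\sum_{z\in\mathcal Z\cap\mathbb R}(z/3)^k\leq3^{-k}N_k-1+\frac2n.$$
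By Lemma \ref{lem:Nk} and Markov's inequality, the right hand side is at most $n^{-1/30}$ with probability tending to $1$. On this event $|z|/3\leq3^{-1/150}$ for all $z\in\mathcal Z$, and in particular $G$ is connected.

Let $L=\lceil300\log_3n\rceil$. The ratio $L/g$ is bounded, so by Lemma \ref{lem:Nk} the sum $\sum_{k\leq L}N_k/(k3^k)$ has bounded expectation. We can therefore fix a graph $G$ in the above event for which this sum is $O(1)$.

If $z$ and $z'$ are the roots attached to $\mu_i$, then $4-\mu_i=3(1-z/3)(1-z'/3)$. By (\ref{eq:mt}),
$$\log\tau(G)=(n-1)\log3-\log n-\sum_{k\geq1}\frac1{k3^k}\sum_{z\in\mathcal Z}z^k.$$
The terms with $k>L$ contribute $O(1/n)$. In the others we insert (\ref{eq:ihara}). Since $\sum_{k\geq1}\frac{1+(-1)^k}{k3^k}=\log\frac98$, we find
$$\log\tau(G)=n\log\frac{27}8-\log n+\sum_{k\leq L}\frac1k+O(1).$$
The harmonic sum is $\log\log n+O(1)$, and $(27/8)^n=\alpha^m$.
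\end{proof}

With Theorem \ref{thm:order}, this proves Theorem 1.2.

\section{Remarks and open questions}

Theorem \ref{thm:log} also gives information on graphs close to the maximum. If a reduced graph has at least $\varepsilon\,t(m)$ spanning trees, then its number of vertices of degree different from $4$ is bounded in terms of $\varepsilon$ only.

Regular matroids cannot be replaced by binary ones. A random square matrix over $\mathbb F_2$ is invertible with probability greater than $1/4$. So for even $m$, some binary matroid with $m$ elements has more than $\frac14\binom{m}{m/2}$ bases.

By Theorem \ref{thm:main}, $\beta(10)>t(10)$. We do not know whether $\beta(m)=t(m)$ for all large $m$, nor whether $t(m)\,\alpha^{-m}m/\log m$ converges along the even integers.

The graphs of Section 6 are far from planar, and the bound of Section 3 only sees the universal cover. The method therefore does not reach the planar constant conjectured in \cite{Ken}.

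\begin{thebibliography}{MWW04}

\bibitem[Bas92]{Bas} H. Bass. The Ihara--Selberg zeta function of a tree lattice. \textit{Internat. J. Math.}, 3:717--797, 1992.

\bibitem[BS87]{BrS} A. Broder and E. Shamir. On the second eigenvalue of random regular graphs. In \textit{28th Annual Symposium on Foundations of Computer Science}, 286--294, 1987.

\bibitem[BS10]{BuS} K. Buchin and A. Schulz. On the number of spanning trees a planar graph can have. In \textit{Algorithms -- ESA 2010}. arXiv:0912.0712.

\bibitem[CY99]{CY} F. Chung and S.-T. Yau. Coverings, heat kernels and spanning trees. \textit{Electron. J. Combin.}, 6:R12, 1999.

\bibitem[ES63]{ES} P. Erd\H{o}s and H. Sachs. Regul\"are Graphen gegebener Taillenweite mit minimaler Knotenzahl. \textit{Wiss. Z. Martin-Luther-Univ. Halle-Wittenberg Math.-Natur. Reihe}, 12:251--257, 1963.

\bibitem[FK52]{FK} B. Fuglede and R. V. Kadison. Determinant theory in finite factors. \textit{Ann. of Math.}, 55:520--530, 1952.

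\bibitem[Gri76]{Gri} G. R. Grimmett. An upper bound for the number of spanning trees of a graph. \textit{Discrete Math.}, 16:323--324, 1976.

\bibitem[Ken96]{Ken} R. Kenyon. Tiling a rectangle with the fewest squares. \textit{J. Combin. Theory Ser. A}, 76:272--291, 1996.

\bibitem[KNS]{KNS} S. Klee, B. Narayanan and L. Sauermann. Sharp estimates for spanning trees. Preprint.

\bibitem[Kos95]{Kos} A. V. Kostochka. The number of spanning trees in graphs with a given degree sequence. \textit{Random Structures Algorithms}, 6:269--274, 1995.

\bibitem[LP16]{LP} R. Lyons and Y. Peres. \textit{Probability on Trees and Networks}. Cambridge University Press, 2016.

\bibitem[Lyo05]{Lyo05} R. Lyons. Asymptotic enumeration of spanning trees. \textit{Combin. Probab. Comput.}, 14:491--522, 2005.

\bibitem[Lyo10]{Lyo10} R. Lyons. Identities and inequalities for tree entropy. \textit{Combin. Probab. Comput.}, 19:303--313, 2010.

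\bibitem[McK83]{McK} B. D. McKay. Spanning trees in regular graphs. \textit{European J. Combin.}, 4:149--160, 1983.

\bibitem[MWW04]{MWW} B. D. McKay, N. C. Wormald and B. Wysocka. Short cycles in random regular graphs. \textit{Electron. J. Combin.}, 11:R66, 2004.

\bibitem[Oxl11]{Oxl} J. Oxley. \textit{Matroid Theory}, second edition. Oxford University Press, 2011.

\bibitem[Sey80]{Sey} P. D. Seymour. Decomposition of regular matroids. \textit{J. Combin. Theory Ser. B}, 28:305--359, 1980.

\bibitem[Sto07]{Sto} A. Stoimenow. Maximal determinant knots. \textit{Tokyo J. Math.}, 30:73--97, 2007.

\bibitem[WF09]{WF} Y. Watanabe and K. Fukumizu. Graph zeta function in the Bethe free energy and loopy belief propagation. In \textit{Advances in Neural Information Processing Systems 22}, 2009.

\end{thebibliography}

\end{document}
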